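\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{quest}[theo]{Question}
\numberwithin{equation}{section}

\newcommand{\DD}{\mathbb D}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}

\title[Coherence and incoherence on unit tangent bundles]{Partially hyperbolic diffeomorphisms of unit tangent bundles: coherence and the signs of Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\varphi$ be a mapping class of a closed hyperbolic surface $S$. We determine whether the partially hyperbolic diffeomorphisms of $T^1S$ which induce $\varphi$ are dynamically coherent. It was known that none of them is coherent when $\varphi$ has a pseudo-Anosov component. In the remaining case a power of $\varphi$ is a product of Dehn twists along disjoint curves. We prove that if these twists have the same sign, then all such diffeomorphisms are coherent. If both signs occur, then there are robustly coherent ones and robustly incoherent ones. The examples are absolutely partially hyperbolic, volume preserving, stably ergodic and robustly transitive.

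We also characterize coherence by the absence of fixed points for certain lifts. On $T^1S$, coherence implies plaque expansivity and is an open property, but it is not closed.

\medskip\noindent\textbf{Keywords:} partial hyperbolicity, dynamical coherence, mapping class group, collapsed Anosov flows.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a $C^1$ diffeomorphism of a closed $3$-manifold $M$. One calls $f$ \emph{partially hyperbolic} when $Df$ preserves a continuous splitting $TM=E^{ss}\oplus E^c\oplus E^{uu}$ into line bundles such that, for a suitable metric and every $x\in M$,
$$\|Df|_{E^{ss}(x)}\|<\min\{1,\|Df|_{E^c(x)}\|\},\qquad \max\{1,\|Df|_{E^c(x)}\|\}<\|Df|_{E^{uu}(x)}\|.$$
It is \emph{absolutely} partially hyperbolic when the three rates can be separated by constants independent of $x$. It is \emph{dynamically coherent} when it preserves foliations tangent to $E^{cs}=E^{ss}\oplus E^c$ and $E^{cu}=E^c\oplus E^{uu}$; their intersection is the \emph{center foliation}. A property holds \emph{robustly} if it holds in a $C^1$-neighborhood of $f$.

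Let $S$ be a closed oriented surface of genus at least two, and let $\cM(S)$ be its mapping class group. The normalized derivative defines a homomorphism $\iota\colon\cM(S)\to\cM(T^1S)$. Bonatti, Gogolev, Hammerlindl and Potrie \cite[Theorems 1.1 and 1.2]{BGHP} proved that each class $\iota(\varphi)$ contains an absolutely partially hyperbolic, volume preserving, stably ergodic diffeomorphism. For pseudo-Anosov $\varphi$ they made it robustly transitive and robustly incoherent. They asked which of their examples are coherent, and whether the coherent ones are plaque expansive.

Much has been learned since. Every partially hyperbolic diffeomorphism of $T^1S$ is a \emph{collapsed Anosov flow} \cite{BFP,FP,HP}, and in particular a factor of a self orbit equivalence of the geodesic flow. Conversely, self orbit equivalences of oriented Anosov flows are realized by partially hyperbolic diffeomorphisms \cite[Appendix B]{BM}. As for coherence, Barthelm\'e, Fenley, Frankel and Potrie showed that on $T^1S$ it always holds in the homotopy class of the identity \cite{BFFP2}, and that it always fails when the class induced on $S$ has a pseudo-Anosov component \cite{BFFP1}. The case of Dehn twists, which includes the original examples of \cite{BGP}, is left open in \cite{BFFP1}. We settle it here, together with all the other remaining classes.

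\subsection{Coherence in each mapping class}

A \emph{multitwist} is a product $\tau_{\gamma_1}^{n_1}\cdots\tau_{\gamma_d}^{n_d}$, with $d\ge0$ and $n_i\neq0$, of Dehn twists along disjoint, essential, pairwise non-isotopic simple closed curves. We call it \emph{mixed} if two of the $n_i$ have opposite signs, and \emph{definite} otherwise. The curves and exponents are determined by the multitwist. So, by the Nielsen--Thurston classification \cite{FM}, each mapping class falls into exactly one case of the following theorem.

\begin{theo}\label{t.main}
Let $\varphi\in\cM(S)$.
\begin{enumerate}
\item If a positive power of $\varphi$ is a definite multitwist, then every partially hyperbolic diffeomorphism of $T^1S$ inducing $\varphi$ is dynamically coherent.
\item If a positive power of $\varphi$ is a mixed multitwist, then $\iota(\varphi)$ contains both coherent and incoherent partially hyperbolic diffeomorphisms.
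\item If $\varphi$ has a pseudo-Anosov component, then no partially hyperbolic diffeomorphism of $T^1S$ inducing $\varphi$ is dynamically coherent.
\end{enumerate}
Moreover, each behavior which occurs is realized robustly by a smooth diffeomorphism in $\iota(\varphi)$ which is absolutely partially hyperbolic, volume preserving, stably ergodic and robustly transitive.
\end{theo}

Item (3) is \cite[Theorem A]{BFFP1}; our contribution is (1), (2) and the corresponding examples. The theorem gives the exact range of validity of \cite[Theorem 1.2]{BGHP}: its conclusion holds for $\varphi$ if and only if no positive power of $\varphi$ is a definite multitwist. It also has the following consequence.

\begin{quote}
\emph{There is a $C^1$-open set of transitive, dynamically coherent partially hyperbolic diffeomorphisms of $T^1S$ which have infinite order in the mapping class group.}
\end{quote}

Thus Pujals' classification conjecture \cite{BW} fails even if one assumes both transitivity and coherence. The coherent anomalous examples of \cite{BPP} are not transitive, and \cite[\S2]{BFP} records that none was known over a transitive Anosov flow.

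\subsection{Coherence of an individual diffeomorphism}

In case (2) the mapping class does not decide coherence, and one needs a finer invariant. Write $S=\DD/\Gamma$, where $\DD$ is the hyperbolic disk, and suppose that $f^m$ induces a multitwist. A lift of $f^m$ to $T^1\DD$ is \emph{principal} if it commutes with a subgroup of $\Gamma$ conjugate to the fundamental group of a component of $S\setminus\bigcup\gamma_i$.

Recall from \cite{HPS} that a coherent $f$ is \emph{plaque expansive} if, for some $\eps>0$, any two $\eps$-pseudo-orbits which jump only along center plaques and remain $\eps$-close for all times start in a common center plaque.

\begin{theo}\label{t.criterion}
Let $f$ be a partially hyperbolic diffeomorphism of $T^1S$ such that $f^m$ induces a multitwist, with $m\geq1$. The following are equivalent:
\begin{enumerate}
\item[(a)] $f$ is dynamically coherent;
\item[(b)] no principal lift of $f^m$ has a fixed point;
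\item[(c)] $f$ is dynamically coherent and plaque expansive, with a center foliation homeomorphic to the orbit foliation of the geodesic flow.
\end{enumerate}
These conditions always hold if the multitwist is definite.
\end{theo}

Coherence holds on whole connected components of partially hyperbolic diffeomorphisms in the derived-from-Anosov classes of the $3$-torus \cite{P} and for discretized Anosov flows \cite{Mar}. This fails in case (2).

\begin{coro}\label{c.path}
Among partially hyperbolic diffeomorphisms of $T^1S$, dynamical coherence is $C^1$-open and is not $C^1$-closed. If a power of $\varphi$ is a mixed multitwist, then $\iota(\varphi)$ contains a $C^1$-continuous path of volume preserving, absolutely partially hyperbolic diffeomorphisms which joins a robustly coherent one to a robustly incoherent one.
\end{coro}

\subsection{Questions}

Our results concern $T^1S$ only, since the proofs use the circle at infinity of $S$. In particular, we do not treat the twists along transverse tori of \cite[Theorem 1.3]{BGHP}.

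\begin{quest}
Which self orbit equivalences of a general Anosov flow on a $3$-manifold have a coherent realization? Which have only coherent realizations?
\end{quest}

\subsection{Outline of the paper}

Section~\ref{s.prelim} collects what we need about multitwists and collapsed Anosov flows. Theorem~\ref{t.criterion}, which contains Theorem~\ref{t.main}(1), is proved in Section~\ref{s.criterion}. The main step shows that, under (b), the iterates of a point eventually get past any given place on its center curve, although the twisting keeps lengthening the way there. In Section~\ref{s.coherent} we verify (b) for a version of the construction of \cite{BGP}. In Section~\ref{s.incoherent} we modify this example in a thin tube around a center segment, so that a principal lift acquires a fixed point. Twists of both signs provide the transversality which keeps the new map partially hyperbolic.

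\section{Multitwists and collapsed Anosov flows}\label{s.prelim}

Put $M=T^1S$ and $\hat M=T^1\DD$. Let $\tilde M$ be the universal cover, $\pi\colon\hat M\to\DD$ the projection, and $\cG^t$ the geodesic flow. The endpoints of the geodesic through $x\in\hat M$ are $x_-,x_+\in\partial\DD$. We write $(a,b)$ for the geodesic from $a$ to $b$ and for the corresponding orbit, and $\angle_x(c,c')$ for the angle under which $c,c'\in\partial\DD$ are seen from $\pi(x)$.

A homeomorphism of $M$ induces an outer automorphism of $\Gamma$, the quotient of $\pi_1(M)$ by its center. Its lifts to $\hat M$ correspond bijectively to the automorphisms in this outer class. Each lift therefore has a \emph{boundary map} $\Phi\colon\partial\DD\to\partial\DD$.

\subsection{Dynamics at infinity}

Fix a multitwist and realize its curves $\gamma_i$ by geodesics. Their lifts to $\DD$ will be called \emph{lines}. The distance between distinct lines is bounded below. A \emph{region} is the closure $R$ of a component of the complement of the lines. Its stabilizer $\Gamma_R$ is non-elementary and acts cocompactly on $R$, which is the convex hull of the limit set $\Lambda_R$. There are finitely many regions modulo $\Gamma$.

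The components of $\partial\DD\setminus\Lambda_R$ are the \emph{gaps} of $R$. There is one behind each boundary line, and we give it the sign of the corresponding exponent $n_i$. Recall that $\Lambda_R$ has no isolated points, so gaps have disjoint closures. The $\Gamma_R$-translates of any gap accumulate at every point of $\Lambda_R$, and the pairs of endpoints of axes of $\Gamma_R$ are dense in $\Lambda_R\times\Lambda_R$. Since $S$ is connected, the multitwist is mixed if and only if some region has gaps of both signs.

Exactly one automorphism in the class of the multitwist is the identity on $\Gamma_R$. Let $\Phi_R$ be its boundary map. The next lemma is classical.

\begin{lemm}\label{l.gaps}
The map $\Phi_R$ fixes $\Lambda_R$ pointwise. It moves all points of positive gaps in one direction around the circle, independent of $R$, and all points of negative gaps in the other direction.

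If $R$ and $R'$ share a line $L$, then $\Phi_R$ and $\Phi_{R'}$ differ by an element of $\Gamma$ preserving $L$. The endpoint of $L$ which attracts the gap of $R$ behind $L$ under $\Phi_R$ attracts no other point of the circle under $\Phi_{R'}$.
\end{lemm}

\begin{proof}
The map $\Phi_R$ commutes with $\Gamma_R$, so it fixes $\Lambda_R$. Suppose that $L$ covers $\gamma_i$. With the convention that positive twists turn left, $\Phi_R=g^{n_i}\Phi_{R'}$, where $g$ generates the stabilizer of $L$ and translates to the left as seen from $R$. On the gap of $R$ behind $L$, the map $\Phi_{R'}$ commutes with $g$ and has fixed points. Hence $\Phi_R$ has translation number $n_i$ there, relative to $g$, which gives its direction of motion. The gaps of $R$ and $R'$ behind $L$ are complementary arcs with the same sign. So the attracting endpoint of one is the repelling endpoint of the other.
\end{proof}

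\subsection{The collapsing map}

A \emph{self orbit equivalence} is a homeomorphism which sends oriented orbits to oriented orbits. We use the classification on $T^1S$ in the following form.

\begin{theo}[\cite{BFP,FP,HP}]\label{t.caf}
Let $f\colon M\to M$ be partially hyperbolic. There are a self orbit equivalence $\beta$ of $\cG^t$ and a homotopy equivalence $h\colon M\to M$ with $f\circ h=h\circ\beta$, such that:
\begin{itemize}
\item $h$ has a lift $\hat h$ to $\hat M$ which commutes with $\Gamma$;
\item the restriction of $h$ to an orbit is, up to reparametrization, a $C^1$ immersion tangent to $E^c$;
\item a lift $\tilde h$ to $\tilde M$ maps each weak stable (resp.\ unstable) leaf of $\cG^t$ onto a properly embedded $C^1$ plane tangent to $E^{cs}$ (resp.\ $E^{cu}$).
\end{itemize}
\end{theo}

This is \cite[Corollary 1.4]{HP}, which extends the volume preserving case \cite[Corollary B]{FP}. The collapsed Anosov flows obtained there, through \cite[Theorems B and D]{BFP}, are \emph{strong} in the sense of \cite[Definition 2.10]{BFP}, and this gives the last item. We have made one normalization. The topological Anosov flow in that definition is orbit equivalent to $\cG^t$ \cite{Gh,Br}. Every outer automorphism of $\Gamma$ is induced by a self orbit equivalence of $\cG^t$, so the equivalence can be chosen to act trivially on $\Gamma$, and we have absorbed it into $h$.

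The map $\hat h$ is onto and at bounded distance from the identity, and $\tilde h$ is proper. A lift of a power of $\beta$ with boundary map $\Phi$ sends the orbit $(a,b)$ to $(\Phi a,\Phi b)$.

\subsection{Unstable distance between center curves}

Let $x\in\hat M$, let $\tilde x\in\tilde M$ be a lift, and let $W$ be the weak unstable leaf of $\tilde x$. The orbits in $W$ are indexed by their forward endpoints $c\in\partial\DD\setminus\{x_-\}$. The plane $P=\tilde h(W)$ is foliated by strong unstable leaves of $f$. By the Poincar\'e--Bendixson argument, a transversal to a foliation of a plane meets each leaf at most once. In particular, $\tilde h$ is injective on orbits.

If the image of the orbit indexed by $c$ meets $W^{uu}(\tilde h(\tilde x))$, let $D^u(x,c)$ be the length of the unstable arc from $\tilde h(\tilde x)$ to the crossing point. Otherwise put $D^u(x,c)=\infty$. Lengths are measured in a metric for which $\|Df|_{E^{uu}}\|\geq\lambda>1$.

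\begin{lemm}\label{l.Du}
The function $D^u$ has the following properties.
\begin{enumerate}
\item If $\hat\beta$ lifts a positive power of $\beta$ and has boundary map $\Phi$, then $D^u(\hat\beta x,\Phi c)\ge\lambda D^u(x,c)$, and the two sides vanish together.
\item As $\angle_x(c,x_+)\to0$ one has $D^u(x,c)\to0$, uniformly in $x$. The point of the orbit which is mapped to the crossing point becomes uniformly close to $\tilde x$.
\item For fixed $x$, the sets $\{c: D^u(x,c)\le l\}$, $l<\infty$, are compact subsets of $\partial\DD\setminus\{x_-\}$, and $\{c: D^u(x,c)<\infty\}$ is open.
\item There is $\eps_0>0$ such that $D^u(x,c)\ge\lambda$ and $|s|\le\eps_0$ imply $D^u(\cG^sx,c)\ge1$.
\end{enumerate}
\end{lemm}

\begin{proof}
Item (1) follows from $f\circ h=h\circ\beta$.

In a box of uniform size, each component of $P$ is a graph on which $E^c$ and $E^{uu}$ are almost constant and uniformly transverse. Suppose that $p,q\in P$ are joined in $P$ by a path of small diameter. Then every complete center curve in $P$ through $q$ crosses $W^{uu}(p)$, at a point which is near $p$ along the unstable leaf and near $q$ along the center curve. This and the uniform continuity of $h$ give (2). Here we also use that short center arcs come from short orbit arcs, by compactness and injectivity on orbits.

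For (4), suppose $D^u(\cG^sx,c)=l<1$. As $s'$ goes from $s$ to $0$, follow the point at unstable distance $l$ from $\tilde h(\cG^{s'}\tilde x)$, starting at the crossing point. It traces a path in $P$, of small diameter if $\eps_0$ is small. The preceding remark gives $D^u(x,c)<\lambda$.

In (3), compactness holds because the preimage in $W$ of a compact unstable arc is compact. Openness follows from (2), applied at the point which is mapped to the crossing point.
\end{proof}

Reversing time gives the corresponding statements for stable distances.

\section{A criterion for dynamical coherence}\label{s.criterion}

In this section we prove Theorem~\ref{t.criterion}. Let $f$ and $m$ be as in its statement, and let $h$ and $\beta$ be given by Theorem~\ref{t.caf}. Denote by $\hat f_R$ and $\hat\beta_R$ the lifts of $f^m$ and $\beta^m$ which commute with $\Gamma_R$. The $\hat f_R$ are the principal lifts, and $\hat f_R\circ\hat h=\hat h\circ\hat\beta_R$.

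The map $\hat\beta_R$ preserves each orbit in $K_R=\{x\in\hat M: x_-,x_+\in\Lambda_R\}$. Thus
$$\hat\beta_R(x)=\cG^{t_R(x)}(x),\qquad x\in K_R,$$
for a continuous function $t_R$ on the compact space $K_R/\Gamma_R$.

\subsection{Fixed points of principal lifts}

As in \cite{BGHP,BFFP1}, we compare the expansion of unstable leaves with the dynamics at infinity.

\begin{lemm}\label{l.time}
The lift $\hat f_R$ has a fixed point if and only if $t_R$ has a zero. If $t_R$ has no zero, then $t_R>0$.
\end{lemm}

\begin{proof}
A zero of $t_R$ is sent by $\hat h$ to a fixed point. Conversely, the preimage under $\hat h$ of a fixed point is non-empty, compact and $\hat\beta_R$-invariant. By Lemma~\ref{l.gaps}, an $\omega$-limit point in this set belongs to $K_R$. Its iterates form a bounded monotone sequence in a flow line, so they converge to a zero of $t_R$.

Suppose that there is no zero and that $t_R(x)<0$. Then $\hat\beta_R^nx$ tends to $x_-$ along its orbit. By Lemma~\ref{l.Du}(3), there is $c\in\Lambda_R\setminus\{x_-\}$ with $D^u(x,c)\ge1$. Then $D^u(\hat\beta_R^nx,c)\ge1$ for all $n\geq0$, while $\angle_{\hat\beta_R^nx}(c,x_+)\to0$. This contradicts Lemma~\ref{l.Du}(2).
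\end{proof}

\begin{prop}\label{p.signs}
If $t_R$ has a zero, then $R$ has gaps of both signs.
\end{prop}

\begin{proof}
Let $t_R(x)=0$, and identify $\partial\DD\setminus\{x_-\}$ with an ordered line. The set $Z=\{c:D^u(x,c)=0\}$ contains $x_+$, and is compact and $\Phi_R$-invariant. Its extreme points $c_1\le c_2$ are therefore fixed. If $c$ is slightly larger than $c_2$, then $D^u(x,c)$ is finite, so $D^u(x,\Phi_R^{-n}c)\to0$. By Lemma~\ref{l.Du}(3), $\Phi_R^{-n}c$ accumulates only on $Z$, and hence converges to $c_2$. Thus $\Phi_Rc>c$. In the same way $\Phi_Rc<c$ for $c$ slightly smaller than $c_1$. Now apply Lemma~\ref{l.gaps}.
\end{proof}

\begin{prop}\label{p.incoherent}
If $t_R$ has a zero, then $f$ is not dynamically coherent.
\end{prop}

\begin{proof}
Let $t_R(x)=0$ and $p=\hat h(x)$. For $c\in\Lambda_R$ close to $x_+$, the number $D^u(x,c)$ is finite and satisfies $D^u(x,c)\ge\lambda D^u(x,c)$. It is therefore zero. So $(x_-,c)$ contains a point $x'$ close to $x$ with $\hat h(x')=p$. This point is fixed by $\hat\beta_R$, since $\hat\beta_Rx'$ is a nearby point of the same orbit with the same image. Repeat the argument at $x'$ with stable distances. We find that every orbit of $K_R$ passing close enough to $x$ contains a fixed point of $\hat\beta_R$ in $\hat h^{-1}(p)$.

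Choose non-commuting $g_1,g_2\in\Gamma_R$ whose axes are such orbits, and let $x_1,x_2$ be the fixed points on them. The orbit segment $J_i$ from $x_i$ to $g_ix_i$ is $\hat\beta_R$-invariant, and $\hat h(J_i)$ joins $p$ to $g_ip$.

Assume that $f$ is coherent. We claim that $\hat h(J_i)$ lies in a center leaf (compare the argument on circle factors in \cite[\S3]{FU}). Two points whose forward orbits stay close enough lie in one center-stable plaque. Otherwise the unstable arc from one of them to the plaque of the other would grow. With the symmetric fact, two points whose full orbits stay close enough lie in one center plaque.

Take a short subinterval $J\subset J_i$. Let $\Pi$ be the composition of $\hat h|_J$ with the projection to the plaque space of a chart of the center foliation. The map $\hat\beta_R$ is an increasing homeomorphism of $J_i$, so each non-fixed point has a neighborhood all of whose iterates are short. Hence $\Pi$ is locally constant off the fixed set. It also takes a single value on the fixed points in $J$. By continuity $\Pi$ is constant, which proves the claim.

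Thus one center leaf in $M$ carries two based loops which represent $g_1$ and $g_2$ in $\Gamma$. This is impossible for a line or a circle.
\end{proof}

\subsection{Progress along center curves}

Assume now that all the functions $t_R$ are positive, and let $t_0>0$ be a common lower bound. Fix $0<\eps\le\min\{\eps_0,t_0/4\}$. Given a lift $\hat\beta$ of $\beta^m$ with boundary map $\Phi$, a \emph{chain} is a sequence in $\hat M$ with
$$x_{n+1}=\cG^{s_n}(\hat\beta x_n),\qquad |s_n|\le\eps.$$

\begin{prop}\label{p.progress}
Let $(x_n)_{n\geq0}$ be a chain with $x_0\in(a,b)$. There is a sequence $n_j\to\infty$ such that
$$\angle_{x_{n_j}}(\Phi^{n_j}c,\Phi^{n_j}a)\to0\qquad\text{for every }c\neq b.$$
\end{prop}

\begin{proof}
Changing the lift replaces $x_n$ and $\Phi^n$ by $g_nx_n$ and $g_n\Phi^n$, for some $g_n\in\Gamma$. This does not affect the statement, so we may change the lift freely.

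Through its action on endpoints, $\Phi$ permutes the lines and the regions. Choose regions $R_n$ with $\pi(x_n)\in\Phi^n(R_n)$. Each $R_n$ meets $(a,b)$, and the regions which meet $(a,b)$ are ordered along it like an interval of $\ZZ$. (If $(a,b)$ is a line, take all the $R_n$ equal.)

\smallskip\noindent\emph{Case 1: infinitely many regions occur.} Then a subsequence $R_{n_j}$ tends to $b$ or to $a$. Suppose it tends to $b$, and let $c\ne b$. The number of lines separating $R_{n_j}$ from $\{a,c\}$ tends to infinity. So does the number of lines separating $\pi(x_{n_j})$ from $\{\Phi^{n_j}a,\Phi^{n_j}c\}$. Since lines are uniformly separated, the conclusion follows.

If the subsequence tends to $a$, the same argument gives $\angle_{x_{n_j}}(\Phi^{n_j}c,\Phi^{n_j}b)\to0$ for all $c\neq a$. But there is $c\ne a$ with $D^u(x_0,c)\ge1$, and items (1) and (4) of Lemma~\ref{l.Du} give $D^u(x_n,\Phi^nc)\ge1$ for all $n$. This contradicts item (2).

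\smallskip\noindent\emph{Case 2: finitely many regions occur.} Let $R$ be the last one, in the order along $(a,b)$, which occurs infinitely often. We use the lift $\hat\beta_R$. The points $a_n=\Phi_R^na$ and $b_n=\Phi_R^nb$ converge monotonically to points $a_\infty,b_\infty\in\Lambda_R$. These are distinct. Otherwise $a$ and $b$ would lie in the union of one gap and its attracting endpoint, and $(a,b)$ would miss $R$.

Use the upper half-plane with $a_\infty=0$ and $b_\infty=\infty$. For large $n$, the sequence $|a_n|$ is non-increasing. Set
$$r_n=|\pi(x_n)|,\qquad A_n=|a_n|/r_n,\qquad B_n=r_n/|b_n|.$$
We first show that $B_n\to0$. If $b\in\Lambda_R$, then $B_n=0$. Otherwise all the geodesics $(a_n,b_n)$ leave $R$ through the same vertical line. By the choice of $R$, the point $\pi(x_n)$ is not beyond this line when $n$ is large, so its real part is bounded. The equation of the geodesic gives
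$$r_n^2=(a_n+b_n)\operatorname{Re}\pi(x_n)-a_nb_n=O(|b_n|),$$
and so $B_n\to0$. Symmetrically, $A_n\to0$ along the infinitely many $n$ for which $\pi(x_n)\in R$.

If $A_n$ and $B_n$ are small, then $x_n$ is close to the upward unit vector at $ir_n$, which belongs to $K_R$. The map $\hat\beta_R$ is uniformly continuous and $\log|\cdot|$ is $1$-Lipschitz on the hyperbolic plane. Hence there is $\eta>0$ such that
\begin{equation}\label{e.drift}
A_n,B_n\le\eta\quad\Longrightarrow\quad r_{n+1}\ge e^{t_0/2}r_n.
\end{equation}
Start at a large $n$ with $A_n\le\eta$. By induction \eqref{e.drift} applies at all later times. Therefore $r_n\to\infty$, and the distance from $x_n$ to the orbit $(a_\infty,b_\infty)$ tends to zero.

Suppose first that $b_\infty$ attracts no other point under $\Phi_R$. Then $b=b_\infty$, and for each $c\ne b$ the sequence $\Phi_R^nc$ has a limit different from $b$. Since $\pi(x_n)\to b$, the conclusion follows.

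Otherwise $b_\infty$ is the attracting endpoint of a gap of $R$. Let $L$ be the corresponding line, oriented towards $b_\infty$, and let $R'$ be the region across it. The orbits $L$ and $(a_\infty,b_\infty)$ are asymptotic, so the distance from $x_n$ to the orbit $L$ tends to zero. Write $\hat\beta_{R'}=g\hat\beta_R$, where $g$ preserves $L$. The corresponding chain for $\hat\beta_{R'}$ is $x'_n=g^nx_n$, and its distance to the orbit $L$ also tends to zero. Since $L\subset K_{R'}$, the proof of \eqref{e.drift} shows that $x_n'$ tends to $b_\infty$ along $L$. Hence its forward endpoint $\Phi_{R'}^nb$ tends to $b_\infty$. By Lemma~\ref{l.gaps}, $b_\infty$ attracts no other point under $\Phi_{R'}$, and we conclude as in the previous paragraph.
\end{proof}

After decreasing $\eps$, the proposition also holds with time reversed.

\begin{coro}\label{c.expansive}
Let $(x_n)_{n\in\ZZ}$ and $(x'_n)_{n\in\ZZ}$ be chains for the same lift which remain at bounded distance. If $x_0'$ is close to $x_0$, then the two points lie on the same orbit of $\cG^t$.
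\end{coro}

\begin{proof}
Let $x_0\in(a,b)$ and $x_0'\in(a',b')$. Closeness is only used to ensure $a'\ne b$ and $b'\ne a$. If $b'\neq b$, then the endpoints of $x'_{n_j}$ are seen from $x_{n_j}$ under an angle tending to zero. This is impossible for a geodesic at bounded distance. So $b'=b$, and by reversing time $a'=a$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.criterion}}

Clearly (c) implies (a). Lemma~\ref{l.time} and Proposition~\ref{p.incoherent} show that (a) implies (b). By Proposition~\ref{p.signs}, condition (b) holds for definite multitwists.

Assume (b), so that all the $t_R$ are positive. Let $x,x'\in\hat M$ be close points with $\hat h(x)=\hat h(x')$. Then $\hat\beta^nx$ and $\hat\beta^nx'$ have the same image under $\hat h$ for every $n\in\ZZ$, so they remain at bounded distance. By Corollary~\ref{c.expansive}, $x$ and $x'$ are joined by a short orbit segment. Injectivity on orbits gives $x=x'$.

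Thus $h$ is locally injective. By invariance of domain it is a covering map, and being a homotopy equivalence it is a homeomorphism. The images of the weak foliations of $\cG^t$ are $f$-invariant foliations tangent to $E^{cs}$ and $E^{cu}$, and $h$ sends orbits to center leaves.

Finally, take two pseudo-orbits of $f$ as in the definition of plaque expansivity, with a small enough constant. Keep the times divisible by $m$, apply $h^{-1}$, and lift to $\hat M$. We obtain two chains which stay close. Corollary~\ref{c.expansive} shows that they start in the same center plaque. \qed

\begin{lemm}\label{l.open}
Condition (b) is $C^0$-open.
\end{lemm}

\begin{proof}
Let $f_j\to f$ uniformly, and suppose that a principal lift of $f_j^m$ fixes $q_j$. After conjugating by elements of $\Gamma$ and taking a subsequence, $q_j\to q$. Some lift of $f^m$ fixes $q$. For large $j$ it is uniformly close to the given lift of $f_j^m$, so it induces the same automorphism of $\Gamma$. It is therefore principal.
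\end{proof}

\section{Dynamically coherent examples}\label{s.coherent}

In this section $\varphi^m$ is a multitwist. We twist along very short geodesics, as in \cite{BGP}, and apply Theorem~\ref{t.criterion}.

\subsection{The construction}

Take a representative $\psi$ of $\varphi$ in Nielsen's normal form \cite{N}. It permutes disjoint annuli $A_i\cong[-1,1]\times\RR/\ZZ$ around the $\gamma_i$, and $\psi^m=\mathrm{id}$ on the closure $S_0$ of their complement. On $A_i$ it has the form
$$\psi(r,\theta)=\pm(r,\theta+s_i(r)),$$
where $s_i$ is smooth and locally constant near $\pm1$.

For each small $\ell>0$ there is a hyperbolic metric on $S$ which equals $dr^2+\ell^2\cosh^2r\,d\theta^2$ on the annuli and for which $\psi|_{S_0}$ is an isometry. Indeed, cut $S$ along the core curves and extend $\psi|_{S_0}$ to the half-annuli by rotations. The quotient by this periodic map is an orbifold, which has a hyperbolic metric with geodesic boundary of any prescribed lengths. For small lengths, the collar lemma and an isotopy put the metric in the required form near the boundary. If there are no curves, we just take a $\psi$-invariant hyperbolic metric.

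Define $k\colon M\to M$ to be $D\psi$ over $S_0$. Over $A_i$, let $\vartheta$ be the angle of a vector with $\partial_r$. Send $(r,\theta,\vartheta)$ to $(\psi(r,\theta),\vartheta)$ or $(\psi(r,\theta),\vartheta+\pi)$, according to the sign above. Then $k$ preserves the Liouville volume, which is $\ell\cosh r\,dr\,d\theta\,d\vartheta$ over the annuli. It belongs to $\iota(\varphi)$, as one sees by scaling the shear in $D\psi$ to zero. Put
$$f_0=k\circ\cG^1.$$

In the coordinate $\ell\theta$, the twisting function is $\ell s_i(r)$. So, on any ball of fixed radius in $\hat M$, a lift of $k$ is $O(\ell)$-close in the $C^1$ sense to the action of an isometry of $\DD$. In the standard frame of the geodesic flow, $Df_0$ is therefore $O(\ell)$-close to $\operatorname{diag}(e^{-1},1,e)$. By the cone criterion and the shadowing lemma on $T^1\DD$, the following hold for small $\ell$.

\begin{itemize}
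\item The map $f_0$ is absolutely partially hyperbolic. Its bundles are spanned by continuous unit vector fields $e^s,e^c,e^u$ close to those of the flow. Its three rates are within a factor $e^{1/10}$ of $e^{-1}$, $1$ and $e$.
\item Every complete piecewise $C^1$ curve in $\hat M$ whose unit tangent is everywhere close enough to $e^c$, or everywhere close enough to $-e^c$, is shadowed within distance $1$ by an orbit of $\cG^t$.
\end{itemize}

\begin{prop}\label{p.f0}
For small $\ell$, the diffeomorphism $f_0$ is robustly dynamically coherent.
\end{prop}

\begin{proof}
For $a,b\in\Lambda_R$, the center curve $\hat h(a,b)$ is at bounded distance from $(a,b)$, and hence within distance $1$ of this geodesic. So $\hat h(K_R)$ lies over the $1$-neighborhood of $R$. There the lift $\hat k_R$ of $k^m$ commuting with $\Gamma_R$ moves points by $O(\ell)$. Lifts of $k$ commute with $\cG^1$ up to an error $O(\ell)$, so $\hat f_R$ is $O(\ell)$-close to $\cG^m\circ\hat k_R$. Thus $\hat f_R$ has no fixed point in $\hat h(K_R)$, and $t_R$ has no zero. Apply Lemma~\ref{l.time}, Lemma~\ref{l.open} and Theorem~\ref{t.criterion}.
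\end{proof}

In particular the collapsing map $h$ of $f_0$ is a homeomorphism. The center-stable leaves in $\hat M$ are the level sets of
$$B(q)=(\hat h^{-1}q)_+\in\partial\DD,$$
and $B$ is strictly monotone on short arcs transverse to $E^{cs}$. We will need the following unique integrability property.

\begin{lemm}\label{l.unique}
The map $B$ is constant on every $C^1$ arc which is tangent to $E^{cs}$ and nowhere tangent to $E^{ss}$.
\end{lemm}

\begin{proof}
Orient $E^c$ by means of $h$. Orient the arc so that its center component is positive, and say it goes from $q$ to $q'$. Let $x=\hat h^{-1}q\in(a,b)$ and $b'=B(q')$. Concatenate the backward center ray of $q$, the arc, and the forward center ray of $q'$. By domination, the $n$-th image of this curve under a lift of $f_0^m$ is almost tangent to the oriented center bundle when $n$ is large. It is then within distance $1$ of the geodesic joining $\Phi^na$ and $\Phi^nb'$. So this geodesic passes at bounded distance from $\hat\beta^nx$. Proposition~\ref{p.progress} forces $b'=b$.
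\end{proof}

\subsection{Stable ergodicity and robust transitivity}

These properties come from known perturbation results.

\begin{lemm}\label{l.perturb}
Every volume preserving partially hyperbolic diffeomorphism of $M$ is a $C^1$-limit of smooth volume preserving ones which are stably ergodic and robustly transitive.
\end{lemm}

\begin{proof}
The condition $\int\log\|Df|_{E^c}\|\,d\mathrm{vol}\neq0$ is $C^1$-open, and it is dense among volume preserving partially hyperbolic diffeomorphisms \cite{BB}. Smooth maps are dense among volume preserving ones \cite{A}. As the center is one-dimensional, those which are accessible and stably ergodic are dense among the smooth ones \cite{HHU}. Finally, a $C^2$ volume preserving accessible partially hyperbolic diffeomorphism with one-dimensional center and non-zero center exponent is $C^1$-robustly transitive \cite[Theorem F]{Y}.
\end{proof}

\section{Dynamical incoherence for mixed multitwists}\label{s.incoherent}

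We keep the notation of Section~\ref{s.coherent} and prove the following.

\begin{theo}\label{t.surgery}
Suppose that $\varphi^m$ is a mixed multitwist. There is a $C^1$-continuous path of smooth, absolutely partially hyperbolic, volume preserving diffeomorphisms in $\iota(\varphi)$ whose initial point satisfies condition (b) of Theorem~\ref{t.criterion} and whose final point does not.
\end{theo}

We first magnify a tube around an orbit, so that a power of $f_0$ becomes a translation of $\RR^3$. We then modify the translation on a compact set and put the modification back into $M$.

\subsection{An orbit which avoids the twisting}

Fix a region $R$ with gaps of both signs. Choose non-commuting $g_-,g_+\in\Gamma_R$ whose axes are not lines. Let $\hat\sigma$ be the orbit from the repelling point of $g_-$ to the attracting point of $g_+$. Its projection $\sigma\subset M$ is a non-periodic orbit, asymptotic to a periodic orbit at each end.

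For small $\ell$, the geodesic $\hat\sigma$ stays at distance at least $2$ from $\partial R$. To see this, fix one hyperbolic metric. In it, $\hat\sigma$ is at positive distance from $\partial R$, so its orthogonal projections to the boundary lines have bounded length. Hence there is $N$ such that $\hat\sigma$ does not cross $g^N\hat\sigma$, for any generator $g$ of the stabilizer of a boundary line. This property does not depend on the metric. But a geodesic in $R$ at distance in $(0,2)$ from a boundary line has a projection whose length exceeds a universal constant. It then crosses its image under $g^N$ as soon as $N\ell$ is small.

Fix such an $\ell$ from now on. Near the closures of the orbits $k^i\sigma$, the map $k$ commutes with the flow and satisfies $k^m=\mathrm{id}$. Let $T\geq1$ be the smallest integer with $k^T\sigma=\sigma$. It divides $m$. On $\sigma$, the map $k^T$ is a translation of finite order, so it is the identity. Thus the isometry $\psi^T$ is the identity on the component of $S_0$ below $\sigma$.

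It follows that $f_0^T=\cG^T$ near the closure of $\sigma$. In particular the splittings of $f_0$ and $\cG^t$ agree on this closure. The lift $\hat f_T$ of $f_0^T$ which equals $\cG^T$ near $\hat\sigma$ commutes with $\Gamma_R$. Its boundary map $\Psi$ fixes $\Lambda_R$ and satisfies $\Psi^{m/T}=\Phi_R$. So $\Psi$ moves each gap in the same direction as $\Phi_R$.

\subsection{Coordinates in a thin tube}

Let $\cH^s,\cH^u$ be the horocycle flows, with $\cG^t\cH^s_y=\cH^s_{e^{-t}y}\cG^t$ and $\cG^t\cH^u_z=\cH^u_{e^tz}\cG^t$. Fix $x_0\in\sigma$, put $\delta_n=e^{-nT}$, and define $\Theta_n\colon\RR^3\to M$ by
$$\Theta_n(y,t,z)=\cG^t\,\cH^u_{\delta_nz}\,\cH^s_{\delta_ny}(x_0).$$
This map has constant Jacobian. On any given compact set, for large $n$, it is an embedding and satisfies $f_0^T\circ\Theta_n=\Theta_n\circ F$, where
$$F(y,t,z)=(y,t+T,z).$$

\begin{lemm}\label{l.limit}
Along a subsequence, the pullbacks by $\Theta_n$ of $\delta_ne^s$, $e^c$ and $\delta_ne^u$ converge locally uniformly to
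$$e^{t}\partial_y,\qquad \partial_t+\xi^s(t,y)\partial_y+\xi^u(t,z)\partial_z,\qquad e^{-t}\partial_z,$$
where $\xi^s$ and $\xi^u$ are continuous and $T$-periodic in $t$. Moreover, there are smooth $T$-periodic functions $z_-<0<z_+$ and $y_-<0<y_+$ such that, for all $t$,
$$\pm\big(\xi^u(t,z_\pm(t))-z_\pm'(t)\big)<0,\qquad \pm\big(\xi^s(t,y_\pm(t))-y_\pm'(t)\big)>0.$$
\end{lemm}

\begin{proof}
The fields $e^s,e^c,e^u$ are continuous and agree with those of the flow on $\sigma$. This gives the first and third limits, and shows that the $t$-component of $e^c$ tends to $1$.

Pass to a subsequence along which $\cG^{nT}x_0$ and $\cG^{-nT}x_0$ converge. Let $x_1$ be the first limit, and put $\Sigma(t,z)=\cG^t\cH^u_z(x_1)$. Given a compact set in $\RR^3$, fix a large $j$. For large $n$, its image under $\Theta_n$ stays near $\sigma$ for a time $(n-j)T$. On this set we get
$$f_0^{(n-j)T}\,\Theta_n(y,t,z)=\cG^{t-jT}\,\cH^u_z\,\cH^s_{\delta_n^2y}(\cG^{nT}x_0),$$
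which converges in the $C^1$ sense to $\Sigma(t-jT,z)$. The bundle $E^{cs}$ is continuous, invariant, and transverse to the orbits of $\cH^u$. So its pullback by $\Theta_n$ converges to a plane field of the form $\ker(dz-\xi^u(t,z)dt)$, which is $F$-invariant. In the same way, the pullback of $E^{cu}$ converges to $\ker(dy-\xi^s(t,y)dt)$. This gives the second limit.

For $t\in[0,T]$ and small $z$ we may take $j=0$. There $\Sigma$ sends the solutions of
\begin{equation}\label{e.ode}
z'=\xi^u(t,z)
\end{equation}
to arcs tangent to $E^{cs}$ and nowhere tangent to $E^{ss}$. Lift $\Sigma$ to $\hat M$ with $x_1$ on the axis of $g_+$, and put $b=B\circ\Sigma$. This map is strictly monotone in $z$, and by Lemma~\ref{l.unique} it is constant on solutions. So \eqref{e.ode} has unique solutions near the solution $z=0$. Let $H$ be its holonomy from $t=0$ to $t=T$. Since $b(T,z)=\Psi(b(0,z))$, we have
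$$b(0,z)=b(T,Hz)=\Psi(b(0,Hz)).$$
Thus $b(0,\cdot)$ conjugates $H$ to $\Psi^{-1}$.

The axis of $g_+$ is a center curve, so $B$ is constant on it, and $b(0,0)$ is fixed by $g_+$. This point belongs to $\Lambda_R$ and is not an endpoint of a gap. Hence gaps of both signs accumulate on it from both sides. We conclude that \emph{$H(z)-z$ takes both signs on each side of $0$, arbitrarily close to $0$.}

Choose a small $z_0>0$ with $H(z_0)<z_0$. For small $\eta>0$, a solution $z_\eta$ of $z'=\xi^u+\eta$ starting at $z_0$ is close to the unique solution of \eqref{e.ode}. So it is positive and $z_\eta(T)<z_0$. For a large constant $C$, the function
$$t\mapsto\max\{z_\eta(t),\,z_0-C(T-t)\}$$
equals $z_0$ at $t=0$ and $t=T$, and its derivative is at least $\xi^u+\eta$ almost everywhere. Extend it periodically and smooth it by convolution to obtain $z_+$. The other three functions are obtained symmetrically, reversing time for $y_\pm$.
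\end{proof}

Put $\omega^s=dy-\xi^sdt$ and $\omega^u=dz-\xi^udt$. The limit frame of Lemma~\ref{l.limit} is orthonormal for the norm
\begin{equation}\label{e.norm}
\|v\|_*^2=e^{-2t}\omega^s(v)^2+dt(v)^2+e^{2t}\omega^u(v)^2.
\end{equation}

\subsection{A local model with a fixed point}

Item (ii) below plays the role of the $h$-transversality of \cite{BGHP}.

\begin{prop}\label{p.plug}
There are a compact set and a smooth family $F_r$, $r\in[0,1]$, of diffeomorphisms of $\RR^3$ such that:
\begin{enumerate}
\item[(i)] $F_r=F$ outside the compact set, and $F_r$ preserves a smooth volume $\Omega_r$, depending smoothly on $r$, which is standard outside this set;
\item[(ii)] for a non-zero tangent vector $v$, neither of the sequences $e^{\pm jT/2}\|DF_r^jv\|_*$, $j\in\ZZ$, is bounded;
\item[(iii)] $F_0$ increases the coordinate $t$ by exactly $T$, and $F_1$ has a fixed point.
\end{enumerate}
\end{prop}

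\begin{proof}
\emph{Step 1: straightening.} Reparametrize the $z$-axis by increasing diffeomorphisms which depend $T$-periodically on $t$ and are the identity far away. Choose them so that the new coordinate $z\in\pm[1,2]$ corresponds to the old coordinate $z_\pm(t)+\eta(z\mp1)$, with $\eta$ small. Do the same for $y$. This change commutes with $F$, preserves the form of $\omega^s$ and $\omega^u$ up to positive factors, and changes \eqref{e.norm} to an equivalent norm. By Lemma~\ref{l.limit}, there is $c_0>0$ such that in the new coordinates
\begin{equation}\label{e.sign}
\pm\xi^u\le-c_0\ \text{ for }z\in\pm[1,2],\qquad \pm\xi^s\ge c_0\ \text{ for }y\in\pm[1,2].
\end{equation}
The standard volume now has a smooth density $\nu$, which is $T$-periodic in $t$ and bounded away from zero. We use these coordinates for the rest of the proof.

\smallskip\noindent\emph{Step 2: a vector field.} Choose smooth functions on $\RR$ as follows.
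\begin{itemize}
\item $\alpha$ is even, non-increasing on $[0,\infty)$, equal to $1$ exactly on $[-1,1]$, and zero outside $(-2,2)$. Put $\chi(s)=\alpha(s/2)$ and $w(s)=s\,\alpha(4s)$.
\item $\kappa$ is even, takes values in $[0,1]$, is supported in $[-1,1]$, and equals $1$ exactly at $0$. Put $C=1+\max|\kappa'|$.
\item $u$ is odd, positive on $(0,2)$, zero on $[2,\infty)$, and $u(s)=Cs$ for $|s|\le1/2$. On $[1,2]$ we require $|u|,|u'|\le\eps$, where $\eps e^{3\eps}<c_0$.
\end{itemize}
Define $Y_r=\rho\,\partial_t+U\partial_z-V\partial_y$ by
\begin{align*}
\rho&=1-r\,\kappa(t)\alpha(y)\alpha(z),\\
U&=r\,\chi(t)\chi(y)\big(u(z)+\tfrac12\kappa'(t)w(z)\big),\\
V&=r\,\chi(t)\chi(z)\big(u(y)-\tfrac12\kappa'(t)w(y)\big).
\end{align*}
This field equals $\partial_t$ outside $(-4,4)^3$, and its Euclidean divergence vanishes near the origin. Along its orbits, $t$ and $|z|$ are non-decreasing and $|y|$ is non-increasing. The sets $\{|y|\ge2\}$ and $\{|z|\ge2\}$ are invariant. The involution $(y,t,z)\mapsto(z,-t,y)$ sends $Y_r$ to $-Y_r$ and exchanges the two conditions in \eqref{e.sign}.

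The function $\cL=t+z^2-y^2$ satisfies $Y_r\cL=\rho+2zU+2yV>0$, except at the origin when $r=1$. That point is a zero of $Y_1$. Hence each half-orbit either converges to this zero, or escapes with $t\to\pm\infty$. Denote the flow by $Y_r^s$.

\smallskip\noindent\emph{Step 3: transversality.} Let $v=(v_y,v_t,v_z)$ be a non-zero solution of the linearized flow along an orbit. We show that the following cannot both hold.
\begin{itemize}
\item[(P)] For all very negative times, $v\in\RR\partial_z$.
\item[(F)] At some arbitrarily large times, $\omega^u(v)=0$ if the forward orbit escapes, and $v_z=0$ if it converges to the origin.
\end{itemize}
Assume (P), with $v_z>0$ initially. If $|y|\geq2$ on the orbit, then $\rho-1$ and $V$ vanish with their derivatives, and $v$ remains a positive multiple of $\partial_z$. If $|z|\ge2$, then $\rho-1$ and $U$ vanish with their derivatives, so $v_t=0$ and $v_z$ is constant. In both cases (F) fails.

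Otherwise $|y|,|z|<2$ throughout, so $U$ is independent of $y$ and $V$ is independent of $z$. During the initial time interval in which $|z|\le1$ or $t\le-1$, we have $\partial_z\rho=0$, and $v$ remains a positive multiple of $\partial_z$. If this interval is all of $\RR$, then (F) fails.

If not, then $1<|z|<2$ from some time on, and the orbit escapes. By symmetry take $z>0$. From that time on, and as long as $t\le1$, we have $U=ru(z)$, so $v_z$ stays positive. Moreover $(\partial_y\rho)v_y=0$. Indeed, while $|y|\geq1$ we have $V=ru(y)$, so that $v_y$ stays zero, and once $|y|\le1$ we have $\partial_y\rho=0$. Therefore
$$\dot v_t=(\partial_t\rho)v_t+(\partial_z\rho)v_z,\qquad\text{with }\partial_z\rho\ge0,$$
and $v_t$ stays non-negative.

So $v_z>0$ and $v_t\ge0$ at the first moment when both $t\ge1$ and $z\geq1$. Afterwards $\dot t=1$, the component $v_t$ is constant, and
$$\dot v_z=r\chi(t)u'(z)v_z+r\chi'(t)u(z)v_t.$$
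The right side vanishes for $t\geq4$, and $\int_1^4|\chi'|=1$. Thus $v_z>-\eps e^{3\eps}v_t$ for $t\ge4$. By \eqref{e.sign},
$$\omega^u(v)=v_z-\xi^uv_t>(c_0-\eps e^{3\eps})v_t\ge0.$$
Again (F) fails.

\smallskip\noindent\emph{Step 4: an invariant density.} Define $\mu>0$ by solving $Y_r(\log\mu)=-\Div Y_r$ along orbits, with $\mu=1$ on $\{\cL=0\}$. On an orbit converging to the zero of $Y_1$, take $\mu=1$ near that zero.

The function $\mu$ is smooth in the point and in $r$. This is clear near an orbit which crosses $\{\cL=0\}$, since the crossing is transverse. For the other orbits, take a ball $N$ about the origin on which $\Div Y_r=0$. Along an orbit segment joining $\frac12N$ to $\partial N$, the function $\cL$ changes by at least a constant $c_1>0$. So the orbit of any point of $\frac12N\cap\{|\cL|<c_1\}$ reaches the level $\cL=0$, in finite or infinite time, without leaving $N$. Hence $\mu=1$ on this neighborhood of the origin, for all $r$. Smoothness then propagates along orbits.

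The flow preserves the density $\mu$, and $\mu=1$ outside the tube $\{|y|,|z|\le4\}$. For $\pm t\ge4$ it is a function $\mu_\pm(y,z)$. The divergence theorem gives $\iint(\mu_+-\mu_-)\,dy\,dz=0$.

\smallskip\noindent\emph{Step 5: matching the volume.} We look for a smooth function $\zeta$, $T$-periodic in $t$ and zero on the tube, with $1+\zeta>0$ everywhere and $1+\zeta=\nu$ for large $|y|+|z|$, such that
\begin{equation}\label{e.marginals}
\int(\mu_-+\zeta-\nu)\,dz\equiv0,\qquad\int(\mu_++\zeta-\nu)\,dy\equiv0.
\end{equation}
The function $\zeta_0=(1-\chi(y/2)\chi(z/2))(\nu-1)$ has all these properties except \eqref{e.marginals}. Let $p(y,t)$ and $q(t,z)$ be the two integrals for $\zeta_0$. They are compactly supported in $y$ and $z$, and by Step 4 we have $\int p\,dy=\int q\,dz=:I(t)$. Take a bump function $\phi$ supported in $(4,\infty)$, with integral $1$ and very small supremum. Then
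$$\zeta=\zeta_0-p(y,t)\phi(z)-q(t,z)\phi(y)+I(t)\phi(y)\phi(z)$$
is as required. The density $\mu+\zeta$ is preserved by $Y_r^T$, because this map equals $F$ outside the tube.

By \eqref{e.marginals}, integration along the $z$-lines gives a diffeomorphism $P_-$ which changes only $z$, commutes with $F$, is the identity for large $|y|+|z|$, and pulls the density $\mu_-+\zeta$ back to $\nu$. In the same way we get $P_+$, which changes only $y$ and pulls $\mu_++\zeta$ back to $\nu$. Taking convex combinations with the identity, we obtain a diffeomorphism $P$ which preserves $t$, equals $P_\pm$ for $\pm t\ge1$, and is the identity for large $|y|+|z|$. All these objects depend smoothly on $r$. Set
$$F_r=P^{-1}\circ Y_r^T\circ P,\qquad \Omega_r=P^*\big((\mu+\zeta)\,dy\,dt\,dz\big).$$
Then (i) and (iii) hold.

\smallskip\noindent\emph{Step 6: proof of (ii).} Suppose that $e^{-jT/2}\|DF_r^jv\|_*$ is bounded. We check that the solution of the linearized flow through $DP(v)$ satisfies (P) and (F), contrary to Step 3.

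If the backward orbit escapes, then \eqref{e.norm} forces $DF_r^jv\in\RR\partial_z$ for very negative $j$, and $P_-$ preserves this direction. If the forward orbit escapes, then \eqref{e.norm} forces $\omega^u(DF_r^jv)=0$ for large $j$, and $P_+$ preserves $\omega^u$.

On a half-orbit converging to the origin we have $r=1$, the choice of norm is irrelevant, and $\kappa'(t)\to0$. If it is a backward half-orbit, then $y\equiv0$, and near the origin
$$\dot v_t=-\kappa'v_t,\qquad \dot v_y=-(C-\kappa'/2)v_y.$$
These components are $O(e^{s/2})$ as the time $s$ tends to $-\infty$ only if they vanish. If it is a forward half-orbit, then $z\equiv0$ and eventually $\dot v_z=(C+\kappa'/2)v_z$. Since $C\ge1$, this forces $v_z=0$.

The other sequence in (ii) is treated by applying the involution of Step 2, which exchanges the roles of $P_-$ and $P_+$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.surgery}}

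Return to the coordinates of Lemma~\ref{l.limit}, and take $n$ in its subsequence. Let $Q$ be a closed ball whose interior contains the compact set of Proposition~\ref{p.plug} and its image under $F$. For large $n$, the map $\Theta_n$ embeds $Q$. The sets $f_0^i\Theta_n(Q)$, $0\le i<T$, are disjoint, since they shrink to compact segments of the distinct orbits $k^i\sigma$.

Let $G$ be equal to $\Theta_n\circ F_r\circ F^{-1}\circ\Theta_n^{-1}$ on $\Theta_n(Q)$ and to the identity elsewhere. Put
$$f_{n,r}=G\circ f_0.$$
Since $G$ is supported in a ball, $f_{n,r}\in\iota(\varphi)$. On any given compact subset of $\RR^3$, for large $n$,
\begin{equation}\label{e.conj}
f_{n,r}^T\circ\Theta_n=\Theta_n\circ F_r.
\end{equation}

Let $\Delta$ be the push-forward by $\Theta_n$ of $\Omega_r-dy\,dt\,dz$, multiplied by the constant Jacobian of $\Theta_n$. Then $G_*(f_0^T)_*(\mathrm{vol}+\Delta)=\mathrm{vol}+\Delta$. It follows that $f_{n,r}$ preserves the smooth volume $\mathrm{vol}+\sum_{i=0}^{T-1}(f_0^i)_*\Delta$. In particular it is chain recurrent.

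To prove partial hyperbolicity we use a theorem of Sacker--Sell and Selgrade \cite{SS,Se}: \emph{a continuous vector bundle automorphism over a chain recurrent homeomorphism of a compact metric space is uniformly hyperbolic, provided no non-zero vector has a bounded orbit.}

\begin{lemm}
For large $n$ and all $r\in[0,1]$, the map $f_{n,r}$ is absolutely partially hyperbolic.
\end{lemm}

\begin{proof}
Let $\|\cdot\|_n$ be the norm for which $\delta_ne^s,e^c,\delta_ne^u$ is orthonormal. In this frame $Df_0$ is diagonal, with entries independent of $n$. By Lemma~\ref{l.limit}, the pullback of $\|\cdot\|_n$ by $\Theta_n$ converges to $\|\cdot\|_*$. Hence $\|Df_{n,r}^{\pm1}\|_n$ is bounded independently of $n$ and $r$.

Suppose that, for infinitely many $n$, there is $r_n$ such that $e^{-1/2}Df_{n,r_n}$ has a non-zero bounded orbit. After shifting and scaling it, we get a vector $v_n$, based at a point $q_n$, with
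\begin{equation}\label{e.bounded}
\|v_n\|_n=1,\qquad e^{-j/2}\|Df_{n,r_n}^jv_n\|_n\le2\quad\text{for all }j\in\ZZ.
\end{equation}
The orbit of $q_n$ must meet $\Theta_n(Q)$ at some time $j$ with $|j|\le10$. If it did not, the derivative would be that of $f_0$ during these times. One component of $v_n$ has size at least $1/\sqrt3$, so the quantity in \eqref{e.bounded} would be at least $e^4/\sqrt3$ for $j=10$ or $j=-10$.

Take a subsequence along which this time $j$ is constant and $r_n\to r$. The vectors $Df^j_{n,r_n}v_n$, pulled back to $Q$, have norms bounded above and away from zero. A further subsequence converges to a vector $v\ne0$. By \eqref{e.conj} and \eqref{e.bounded}, the sequence $e^{-iT/2}\|DF_r^iv\|_*$ is bounded. This contradicts Proposition~\ref{p.plug}(ii). The same argument applies to $e^{1/2}Df_{n,r}$.

So both $e^{-1/2}Df_{n,r}$ and $e^{1/2}Df_{n,r}$ are uniformly hyperbolic for large $n$. Their splittings are nested, and together they give a continuous invariant splitting into three bundles whose rates are separated by $e^{-1/2}$ and $e^{1/2}$. The dimensions are constant on $M$. We compute them on the union of the $k$-images of a periodic orbit in the closure of $\sigma$. This compact $f_0$-invariant set misses $\Theta_n(Q)$ for large $n$, so all three dimensions equal one.
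\end{proof}

For $r=0$, the map $F_0\circ F^{-1}$ preserves $t$, so $G$ moves points by $O(\delta_n)$. By Proposition~\ref{p.f0} and Lemma~\ref{l.open}, $f_{n,0}$ satisfies (b) for large $n$.

For $r=1$, lift $\Theta_n$ to $\hat M$ along $\hat\sigma$, and lift $G$ to the map supported in the preimage of the ball $\Theta_n(Q)$. The latter lift commutes with $\Gamma$. Then $\hat f_T$ becomes a lift of $f_{n,1}^T$ which still commutes with $\Gamma_R$ and satisfies \eqref{e.conj} in $\hat M$. It has a fixed point because $F_1$ does. Its $(m/T)$-th power is a principal lift, so $f_{n,1}$ does not satisfy (b).

Finally, by Moser's theorem, we can conjugate the path $r\mapsto f_{n,r}$ by a smooth family of diffeomorphisms isotopic to the identity so that it preserves the Liouville volume. \qed

\subsection{Proof of Theorem~\ref{t.main} and Corollary~\ref{c.path}}

Suppose that $\varphi^m$ is mixed, and take the path of Theorem~\ref{t.surgery}. Its initial point is robustly coherent, by Theorem~\ref{t.criterion} and Lemma~\ref{l.open}. At its final point, the periodic point we created has eigenvalues $e^{-CT}$, $1$ and $e^{CT}$. Extend the path by a small volume preserving perturbation which keeps this periodic orbit and makes it hyperbolic. The fixed point of the principal lift now persists under $C^1$ perturbations. By Theorem~\ref{t.criterion}, the new endpoint is robustly incoherent.

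This proves Theorem~\ref{t.main}(2). Item (1) is part of Theorem~\ref{t.criterion}, and item (3) is \cite[Theorem A]{BFFP1}. For the last assertion we apply Lemma~\ref{l.perturb}, noting that absolute partial hyperbolicity is open. We apply it to $f_0$ for the coherent examples, to the endpoint just constructed for the incoherent examples in case (2), and to the diffeomorphism of \cite[Theorem 1.1]{BGHP} in case (3).

If $f$ is coherent, then by (3) a power of $f$ induces a multitwist. So Theorem~\ref{t.criterion} and Lemma~\ref{l.open} show that coherence is open. Along the above path, the coherent parameters form a non-empty proper open subset of an interval. This subset is not closed, which completes the proof of Corollary~\ref{c.path}. \qed

\end{document}
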